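\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\vac}{\mathbf 1}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ce}{c_{\mathrm{eff}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\tfrac12}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}

\title[Scaling limits and self-duality]{Scaling limits and self-duality of simple vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69, Secondary 17B67, 81R10}

\begin{document}

\begin{abstract}
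We extend quantum Drinfeld--Sokolov reduction to every finitely strongly
generated vertex algebra $V$ and every point of its associated variety.
Each point determines a unique filtration of $V$ whose associated graded
algebra is simple, self-dual and of CFT type. No grading, conformal vector,
unitarity or condition on symplectic leaves is assumed. When $V$ is simple
and of CFT type, this scaling limit has the same effective central charge as
$V$. We deduce a chiral form of the principle that scale invariance implies
conformal invariance: a vertex algebra of CFT type whose two-point functions
are nondegenerate in each weight is M\"obius. For affine vertex algebras at
nilpotent points, the limit is the simple $\cW$--algebra tensored with a Weyl
vertex algebra.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local structure of a vertex algebra $V$ at a point of
its associated variety $X_V=\operatorname{Specm} V/C_2(V)$ (cf. \cite{A}).
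We consider two problems, which turn out to have a common solution.

The first is the problem of reduction, or Higgsing. If $V$ is affine and the
point is a nilpotent element $f$, quantum Drinfeld--Sokolov reduction
\cite{KRW} leads to the simple self-dual vertex algebra $\cW_k(\g,f)$.
C.~Beem, C.~Meneghelli and L.~Rastelli proposed in \cite{BMR} that the vertex
algebras of four-dimensional field theories are described in a similar way, by
free fields and a residual vertex algebra attached to a point of $X_V$. Such
descriptions are known for families of affine vertex algebras and
$\cW$--algebras (cf. \cite{Ad}, \cite{BN}, \cite{J}), and methods of
localization were developed in \cite{AKM} and \cite{ADS}. Drinfeld--Sokolov
reduction needs a nilpotent current algebra and a new grading which fixes the
point. Neither is available at a general point of a general associated
variety. This leaves the question whether every point has a canonical simple
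self-dual vertex algebra attached to it.

The second problem is whether scale invariance implies conformal invariance.
For a graded vertex algebra, it asks for an operator $L(1)$ which completes the
translation and grading operators to an action of $\mathfrak{sl}_2$. The
argument of A.~Zamolodchikov and J.~Polchinski \cite{P} requires unitarity and
a stress tensor, and the theorem of \cite{GLW} on nets of operator algebras
requires modular theory. For non-chiral theories in two dimensions there are
counterexamples (cf. \cite{RC}, \cite{MT}).

We answer the first question affirmatively for all vertex algebras with
$V/C_2(V)$ finitely generated. For the second we give a necessary and
sufficient condition for self-duality which involves only two-point functions.

The construction is as follows. A point $x\in X_V$ is a linear functional on
$V$, and $x(Y(a,z)b)$ is a polynomial in $z^{-1}$. Let $D^d$ be the space of
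all $a$ such that this polynomial is divisible by $z^{-d}$ for every $b$. In a
self-dual vertex algebra, a quasi-primary field of weight $s$ decays like
$z^{-2s}$. We turn this into a definition of weight and put
\begin{equation}\label{def-F}
F^s=\sum_{j+d/2\,\ge\, s}T^jD^d \qquad (s\in\half\Z),
\end{equation}
where $T$ is the translation operator and $j,d\in\Z_{\ge0}$. We prove that this
filtration is compatible with all products, and that
$$S_x(V)=\bigoplus_s F^s/F^{s+1/2}$$
is a simple self-dual vertex algebra of CFT type. We call it the
\emph{scaling limit} of $V$ at $x$.

The main point is that the numerator of a correlation function lies in a
tensor product of finite-dimensional $\mathfrak{sl}_2$--modules, whose highest
weights are given by the rates of decay. By translation invariance it is a sum
of lowest weight vectors. This bounds its degree, and the extremal component is
$\mathfrak{sl}_2$--invariant, although $\mathfrak{sl}_2$ need not act on $V$.

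If $V$ is simple and of CFT type, we show that all its scaling limits have the
same effective central charge as $V$. The limit factors as
$M_\ell\otimes S_x^\perp(V)$, where $M_\ell$ is a Weyl vertex algebra and
$2\ell$ is the rank of the Poisson bracket at $x$. In the last section we
identify $S_x^\perp(V)$ with $\cW_k(\g,f)$ in the affine case.

The limit may have no conformal vector, even when $V$ has one
(Remark~\ref{rem-HV}). We do not prove that $S_x(V)$ is finitely strongly
generated, and we do not determine its associated variety. In particular, our
results do not settle the conjecture of \cite{AM} on the equidimensionality
of $X_V$.

For the basic theory of vertex algebras we refer to \cite{K} and \cite{LL}.
The ground field is $\C$, and $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. Vertex algebras
are purely even, apart from the ghosts in Section~\ref{sect-affine}, and ideals
are $T$--stable. For a formal series $\Phi$, the notation $\deg\Phi\le e$ means
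that every monomial of $\Phi$ has total degree at most $e$.

\section{Self-dual vertex algebras and filtrations at a point}
\label{sect-prelim}

Let $R_V=V/C_2(V)$, where $C_2(V)$ is spanned by the vectors $a_{(-2)}b$.
A \emph{point} of $V$ is a unital algebra homomorphism $R_V\to\C$. Equivalently,
it is a linear map $x:V\to\C$ such that
$$x(\vac)=1,\qquad x(a_{(-1)}b)=x(a)x(b),\qquad x(a_{(n)}b)=0\quad(n\le-2).$$
In particular $x\circ T=0$. Put $\m=\ker x$ and
$$\la a,b\ra=x(Y(a,z)b)\in\C[z^{-1}].$$
Translation covariance and skew-symmetry give
\begin{equation}\label{two-point}
\la Ta,b\ra=\partial_z\la a,b\ra=-\la a,Tb\ra,\qquad
\la a,b\ra(z)=\la b,a\ra(-z).
\end{equation}
For $d\in\Z_{\ge0}$ let
$$D^d=\{a\in V \mid \deg\la a,b\ra\le-d\ \text{ for all } b\in V\}.$$
Then $D^0=V$ and $D^1=\m$. For $a\in\m$ and $d\ge1$ we have
\begin{equation}\label{TD}
a\in D^d\iff Ta\in D^{d+1}.
\end{equation}
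We say that $x$ is \emph{of finite type} if $\dim V/D^d<\infty$ for all $d$.

A vertex algebra is \emph{of CFT type} if
$V=\bigoplus_{s\in\frac12\Z_{\ge0}}V_s$, where $V_0=\C\vac$,
$\dim V_s<\infty$ and $(V_s)_{(n)}V_t\subset V_{s+t-n-1}$. No conformal vector
is required. We denote the grading operator by $L(0)$. The projection
$\varepsilon:V\to V_0=\C$ is a point, called the \emph{vertex}. We say that $V$
is \emph{nondegenerate} if the bilinear form
$$(a,b)_s=\varepsilon(a_{(2s-1)}b)\qquad(a,b\in V_s)$$
is nondegenerate for every $s$.

We say that $V$ is \emph{M\"obius} if there is an operator $L(1)$ of degree
$-1$ such that
\begin{equation}\label{mobius}
[L(1),Y(a,z)]=Y(\Lambda_za,z),\qquad \Lambda_z=L(1)+2zL(0)+z^2T.
\end{equation}
This implies $[L(1),T]=2L(0)$. We call $V$ \emph{self-dual} if it is simple and
has such an operator with $L(1)V_1=0$. This is the usual criterion for the
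existence of a nondegenerate invariant bilinear form (cf. \cite{L1}, \cite{R}).

For any $a\in V$, the span of the vectors $b_{(n)}a$ is stable under all modes
(\cite{DM}, \cite[Proposition 4.5.6]{LL}). Hence the ideal generated by $a$ is
spanned by the vectors $T^jb_{(n)}a$. If $V$ is simple, then for any point $x$
\begin{equation}\label{nonvanishing}
a\ne0\ \Longrightarrow\ \la b,a\ra\ne0\ \text{ for some } b\in V.
\end{equation}

The next lemma is well known.

\begin{lemma}\label{lem-sd}
A self-dual vertex algebra of CFT type is nondegenerate. A nondegenerate vertex
algebra of CFT type is simple.
\end{lemma}

\begin{proof}
Let $V$ be self-dual, let $x=\varepsilon$, and put $Q_t=V_t\cap\ker L(1)$ for
$t>0$. For $q\in Q_t$ we have
\begin{equation}\label{L1}
L(1)T^jq=j(2t+j-1)T^{j-1}q.
\end{equation}
By induction, $L(1)T$ is invertible on $V_s$ and
$V_s=\bigoplus_{0\le j<s}T^jQ_{s-j}$ for $s>0$. If $a\in Q_t$ and $b\in Q_u$,
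then
$$0=\varepsilon(L(1)Y(a,z)b)=(t-u)z\la a,b\ra .$$
So $\la Q_t,Q_u\ra=0$ for $t\ne u$. By (\ref{two-point}) and
(\ref{nonvanishing}), the form $(\,,)_t$ is nondegenerate on $Q_t$. By
(\ref{two-point}), the summands of $V_s$ are mutually orthogonal and
nondegenerate.

Now let $V$ be nondegenerate, and let $a\ne0$ have top homogeneous component
$a_s$. Choose $b\in V_s$ with $(b,a_s)_s=1$. Then $b_{(2s-1)}a=\vac$, so $V$ is
simple.
\end{proof}

A \emph{filtration at $x$} is a decreasing family of subspaces $G^s$,
$s\in\half\Z$, such that $G^s=V$ for $s\le0$, $G^{1/2}=\m$, and
\begin{equation}\label{mult}
(G^s)_{(n)}G^t\subset G^{s+t-n-1}\qquad(n\in\Z).
\end{equation}
The axioms of a vertex algebra are homogeneous, so
$\gr_GV=\bigoplus_sG^s/G^{s+1/2}$ is a graded vertex algebra with weight zero
space $\C\vac$. From (\ref{mult}) we get $TG^s\subset G^{s+1}$ and
\begin{equation}\label{G-decay}
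\deg\la a,b\ra\le-s-t\qquad(a\in G^s,\ b\in G^t).
\end{equation}
In particular $G^d\subset D^d$.

Let $P^s$ be the span of the vectors
\begin{equation}\label{P-mon}
u^1_{(-n_1)}\cdots u^k_{(-n_k)}\vac,\qquad
k\ge0,\quad u^i\in\m,\quad n_i\ge1,\quad \sum_i(n_i-\half)\ge s.
\end{equation}
Every filtration $G$ at $x$ satisfies $P^s\subset G^s$. We write
$T^*_x=\m/(C_2(V)+\m_{(-1)}\m)$ for the Zariski cotangent space of $R_V$
at~$x$.

\begin{lemma}\label{lem-P}
$P$ is a filtration at $x$. The vertex algebra $\gr_PV$ is strongly generated
by its weight $\half$ space, which is a quotient of $T_x^*$. If
$\dim T_x^*<\infty$, then $x$ is of finite type. In particular, if $R_V$ is
finitely generated, then every point is of finite type.
\end{lemma}

\begin{proof}
Clearly $P^0=V$ and $P^{1/2}=\m$. We claim that
$u_{(n)}P^s\subset P^{s-n-1/2}$ for $u\in\m$. For $n<0$ this holds by
definition. For $n\ge0$ we use induction on the length $k$ in (\ref{P-mon}).
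Write the monomial as $v_{(-m)}b$, where $b\in P^{s-m+1/2}$. Then
$$u_{(n)}v_{(-m)}b=v_{(-m)}u_{(n)}b
+\sum_{i=0}^n\binom ni(u_{(i)}v)_{(n-m-i)}b .$$
Write $u_{(i)}v=c\vac+w$ with $w\in\m$. The first term and the terms containing
$w$ lie in $P^{s-n-1/2}$ by induction. The term containing $c$ vanishes unless
$m=n+1-i$, and in that case $b\in P^{s-n-1/2}$. This proves the claim.

Now (\ref{mult}) follows by induction on the length, from the formula for the
modes of $u_{(-m)}a$. The assertion about $\gr_PV$ follows from (\ref{P-mon})
and $C_2(V)+\m_{(-1)}\m\subset P^1$. If $\dim T_x^*<\infty$, then each $V/P^d$
is finite-dimensional, and $P^d\subset D^d$.
\end{proof}

\section{The main theorems and the plan of the proof}
\label{sect-main}

From now on $F$ denotes the family (\ref{def-F}). Our principal result is the
following.

\begin{theorem}\label{thm-main}
Let $V$ be a vertex algebra and let $x$ be a point of finite type.
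\begin{itemize}
\item[(i)] $F$ is a filtration at $x$, and $S_x(V)=\gr_FV$ is a simple
self-dual vertex algebra of CFT type.
\item[(ii)] $F$ is the only filtration at $x$ whose associated graded algebra
is nondegenerate. In particular, it is the only one whose associated graded
algebra is self-dual.
\item[(iii)] $\bigcap_sF^s$ is the largest ideal of $V$ contained in $\ker x$.
It is zero if $V$ is simple.
\end{itemize}
\end{theorem}

The proof has two steps. In Section~\ref{sect-two} we show that $F$ is detected
by two-point functions. In Section~\ref{sect-proof} we bound the degrees of all
correlation functions, which gives both (\ref{mult}) and the operator $L(1)$.

\begin{theorem}\label{thm-scale}
A vertex algebra $V$ of CFT type is self-dual if and only if it is
nondegenerate. In particular, every nondegenerate vertex algebra of CFT type is
M\"obius. In this case $S_\varepsilon(V)\cong V$.
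\end{theorem}

\begin{proof}
One implication is in Lemma~\ref{lem-sd}. Let $V$ be nondegenerate. The spaces
$G^s=\bigoplus_{t\ge s}V_t$ form a filtration at $\varepsilon$ with
$\gr_GV=V$. Since $G^d\subset D^d$, the vertex is of finite type. Theorem
\ref{thm-main}(ii) gives $G=F$, and then $V$ is self-dual by Theorem
\ref{thm-main}(i).
\end{proof}

For $V$ of CFT type put $N_V(s)=\sum_{t\le s}\dim V_t$, and define the
\emph{effective central charge}
$$\ce(V)=\frac{3}{2\pi^2}\limsup_{s\to\infty}\frac{(\log N_V(s))^2}{s}.$$
A vertex algebra of CFT type which is freely generated by $r$ fields has
$\ce=r$.

\begin{theorem}\label{thm-growth}
Let $V$ be a simple, finitely strongly generated vertex algebra of CFT type.
Then $\ce(S_x(V))=\ce(V)$ for every $x\in X_V$.
\end{theorem}

Here $V$ is not assumed to be M\"obius. The proof is in
Section~\ref{sect-growth}.

\section{Two-point functions at a point of finite type}
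\label{sect-two}

In this section and the next, $x$ is of finite type. The spaces $D^d$ form a
filtration of Jantzen type on the $\C[T]$--module $\m$. We first determine the
radicals of the corresponding forms. By (\ref{two-point}), each form
$x(a_{(n)}b)$ is symmetric or skew-symmetric.

\begin{lemma}\label{lem-rad}
For $d\ge1$, the radical of the form $x(a_{(d-1)}b)$ on $D^d$ equals
$D^{d+1}+TD^{d-1}$.
\end{lemma}

\begin{proof}
If $b\in D^d$, then $\deg\la Tc,b\ra\le-d-1$ for all $c$. Hence the radical
contains $D^{d+1}+TD^{d-1}$. For $d=1$ the radical is $D^2$ by definition, so
assume $d\ge2$.

On the finite-dimensional space $U=\m/D^d$ consider the form
$\beta(a,b)=x(a_{(d-2)}b)$. If $\beta(a,T^jb)=0$ for all $j\ge0$ and $b\in\m$,
then by (\ref{two-point}) the coefficients of $z^{-1},\dots,z^{-d+1}$ in
$\la a,b\ra$ vanish, so $a\in D^d$. Thus $\beta$ is nondegenerate. The operator
$T$ is skew-adjoint for $\beta$, and by (\ref{TD}) its kernel on $U$ is
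$D^{d-1}/D^d$. Therefore every linear functional on $U/TU$ has the form
$\beta(c,\cdot)$ with $c\in D^{d-1}$.

Let $a\in D^d$ lie in the radical. The functional $b\mapsto x(a_{(d-1)}b)$ on
$\m$ vanishes on $D^d$. It also vanishes on $T\m$, because
$\deg\la a,Tb\ra\le-d-1$. So it equals $\beta(c,\cdot)$ for some
$c\in D^{d-1}$. Since $(Tc)_{(d-1)}=-(d-1)c_{(d-2)}$, we obtain
$a+Tc/(d-1)\in D^{d+1}$.
\end{proof}

For each $t\in\half\Z_{>0}$ choose a complement $Q_t$ of
$D^{2t+1}+TD^{2t-1}$ in $D^{2t}$. It is finite-dimensional, and the form
$x(a_{(2t-1)}b)$ is nondegenerate on it. Put $W_s=F^s/F^{s+1/2}$. We have
$F^0=V$ and $F^{1/2}=\m$, so $W_0=\C\vac$.

\begin{proposition}\label{prop-dual}\leavevmode
\begin{itemize}
\item[(i)] For $s>0$, the map $(q_j)\mapsto\sum_jT^jq_j$ is an isomorphism
from $\bigoplus_{0\le j<s}Q_{s-j}$ onto $W_s$.
\item[(ii)] For $s\ge0$, the form $x(a_{(2s-1)}b)$ on $F^s$ induces a
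nondegenerate form on $W_s$.
\item[(iii)] A vector $a$ lies in $F^s$ if and only if
$\deg\la a,b\ra\le-s-t$ for all $t$ and all $b\in F^t$.
\end{itemize}
\end{proposition}

\begin{proof}
For $a\in D^d$ and $b\in D^e$, relation (\ref{two-point}) gives
\begin{equation}\label{max}
\deg\la T^ja,T^kb\ra\le-j-k-\max(d,e)\le-(j+d/2)-(k+e/2),
\end{equation}
and the second inequality is strict if $d\ne e$. This proves the ``only if''
part of (iii), and shows that the form in (ii) is defined on $W_s$.

For $t>0$ we have $D^{2t}\subset Q_t+F^{t+1/2}$. For $j\ge1$ we have
$T^jD^0=T^jD^1\subset F^{j+1/2}$. So the map in (i) is surjective. Pull the
form back to $\bigoplus_jQ_{s-j}$. Different summands are orthogonal by
(\ref{max}). On the summand $Q_t$ we get a nonzero multiple of
$x(a_{(2t-1)}b)$, because
$\la T^ja,T^jb\ra=(-1)^j\partial_z^{2j}\la a,b\ra$. Hence the pulled back form
is nondegenerate. This proves (i) and (ii), the case $s=0$ being trivial.

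Finally, suppose that $a\notin F^s$. Then $a\in F^t\setminus F^{t+1/2}$ for
some $t$ with $0\le t<s$. By (ii) there is $b\in F^t$ such that $z^{-2t}$
occurs in $\la a,b\ra$. Since $-2t>-s-t$, this proves (iii).
\end{proof}

\section{Proof of Theorem \ref{thm-main}}
\label{sect-proof}

For $a^1,\dots,a^n\in V$ define the correlation function
$$\Phi(a^1,\dots,a^n)=x\big(Y(a^1,z_1)\cdots Y(a^n,z_n)\vac\big).$$
The rationality argument in the following lemma is the standard one (cf.
\cite{LL}). The use of $\mathfrak{sl}_2$ to obtain a filtration compatible with
products is analogous to Deligne's treatment of the monodromy filtration
\cite[1.6]{D}.

\begin{lemma}\label{lem-key}
Let $a^i\in D^{d_i}$ for $1\le i\le n$. Then
$$\deg\Phi(a^1,\dots,a^n)\le-\half\sum_id_i .$$
The homogeneous component $\Phi_0$ of degree $-\half\sum_id_i$ satisfies
\begin{equation}\label{ward0}
\sum_i\big(z_i^2\partial_{z_i}+d_iz_i\big)\Phi_0=0 .
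\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi=\prod_{i<j}(z_i-z_j)^N$. By locality, for large $N$ the series
$p=\Pi\,\Phi$ does not depend on the order of the vertex operators. If we put
$Y(a^i,z_i)$ last, we see that $p$ has no negative powers of $z_i$. If we put
it first, we see that the powers of $z_i$ are at most
$$m_i=N(n-1)-d_i .$$
Thus $p$ is a polynomial, and $\Phi$ is the expansion of $p/\Pi$ in the region
$|z_1|>\dots>|z_n|$. This expansion preserves total degree. We may assume that
$p\ne0$, so that all $m_i\ge0$.

The polynomials in $z$ of degree at most $m$ form an $\mathfrak{sl}_2$--module
$\mathcal P_m$, with
$$f=\partial_z,\qquad h=2z\partial_z-m,\qquad e=mz-z^2\partial_z .$$
So $p$ belongs to the finite-dimensional module
$\mathcal P_{m_1}\otimes\dots\otimes\mathcal P_{m_n}$. Since $x\circ T=0$ and
$T\vac=0$, we have $\sum_i\partial_{z_i}\Phi=0$, and hence $fp=0$. A nonzero
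homogeneous component of $p$ of degree $k$ is therefore a lowest weight vector
of weight $2k-\sum_im_i$. This weight is at most zero, so
$$k\le\half\sum_im_i=\deg\Pi-\half\sum_id_i .$$
This is the first assertion. If equality holds, the component spans a trivial
submodule and is killed by $e$. Together with
$\sum_iz_i^2\partial_{z_i}\Pi=N(n-1)(\sum_iz_i)\Pi$, this gives (\ref{ward0}).
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{thm-main}.}

\smallskip
\emph{Compatibility with products.} Replacing $a^i$ by $Ta^i$ differentiates
$\Phi$ with respect to $z_i$. So Lemma~\ref{lem-key} gives
$\deg\Phi(a^1,\dots,a^n)\le-\sum_is_i$ whenever $a^i\in F^{s_i}$. Let
$a\in F^s$, $b\in F^t$ and $c\in F^u$. Setting $z_3=0$ in $\Phi(c,a,b)$, we
find that
$$\sum_n x\big(Y(c,z_1)a_{(n)}b\big)z_2^{-n-1}$$
has degree at most $-s-t-u$. Therefore
$$\deg\la c,a_{(n)}b\ra\le-(s+t-n-1)-u .$$
By (\ref{two-point}) and Proposition~\ref{prop-dual}(iii), we get
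$a_{(n)}b\in F^{s+t-n-1}$. Thus $F$ is a filtration at $x$. By
Proposition~\ref{prop-dual}, the vertex algebra $W=\gr_FV$ is of CFT type and
nondegenerate. It is simple by Lemma~\ref{lem-sd}.

\smallskip
\emph{The operator $L(1)$.} Regard $Q_t$ as a subspace of $W_t$. Using
Proposition~\ref{prop-dual}(i), define $L(1)$ on $W$ by (\ref{L1}) and
$L(1)\vac=0$. Then $[L(1),T]=2L(0)$, and $L(1)W_1=0$ because $W_1=Q_1$. We
claim that for all $a^1,\dots,a^n\in W$
\begin{equation}\label{ward}
\sum_i\varepsilon\big(Y(a^1,z_1)\cdots Y(\Lambda_{z_i}a^i,z_i)\cdots
Y(a^n,z_n)\vac\big)=0 .
\end{equation}
Vacuum vectors among the $a^i$ may be omitted. If $a^i\in Q_{t_i}$ for all $i$,
then their correlation function in $W$ is the component $\Phi_0$ of
Lemma~\ref{lem-key} with $d_i=2t_i$, and (\ref{ward}) is (\ref{ward0}). The
general case follows by differentiation, since the relations between $T$,
$L(0)$ and $L(1)$ give
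$$\partial_zY(\Lambda_za,z)=Y(\Lambda_zTa,z).$$

Let $a,b,c,v\in W$. Take $n=2$ and $n=3$ in (\ref{ward}), and set the last
variable equal to zero. We obtain
\begin{align*}
\varepsilon\big(Y(\Lambda_wc,w)v\big)&=-\varepsilon\big(Y(c,w)L(1)v\big),\\
\varepsilon\big(Y(\Lambda_wc,w)Y(a,z)b\big)
&=-\varepsilon\big(Y(c,w)\big(Y(\Lambda_za,z)b+Y(a,z)L(1)b\big)\big).
\end{align*}
Apply the first identity to the coefficients of $Y(a,z)b$ and compare with the
second. This gives
$$\varepsilon\Big(Y(c,w)\big([L(1),Y(a,z)]-Y(\Lambda_za,z)\big)b\Big)=0$$
for all $c$. Since $W$ is simple, (\ref{nonvanishing}) yields (\ref{mobius}).
This proves (i).

\smallskip
\emph{Uniqueness.} Let $G$ be a filtration at $x$ such that $\gr_GV$ is
nondegenerate. If $a\in G^t\setminus G^{t+1/2}$, then $z^{-2t}$ occurs in some
$\la a,b\ra$, so $a\notin D^{2t+1}$. Hence $D^d\subset G^{d/2}$ for all $d$,
and so $F^s\subset G^s$ for all $s$. Conversely, let $a\in G^s$. By
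(\ref{G-decay}) we have $\deg\la a,b\ra\le-s-t$ for all
$b\in F^t\subset G^t$. So $a\in F^s$ by Proposition~\ref{prop-dual}(iii). This
proves (ii).

\smallskip
\emph{The intersection.} By (\ref{mult}), $\bigcap_sF^s$ is an ideal contained
in $\m$. Every ideal contained in $\m$ lies in $D^{2s}\subset F^s$ for all
$s\ge0$. This proves (iii). \qed

\section{Proof of Theorem \ref{thm-growth}}
\label{sect-growth}

Let $a^1,\dots,a^r$ be homogeneous strong generators of $V$, of positive
weights $\Delta_i\le\Delta$, and let $W=S_x(V)$. Fix an integer $M\ge1$ and put
$\theta=1+\Delta/M$. We shall prove that, for $s\in\half\Z_{\ge0}$,
\begin{align}
N_W(s)&\le(2s+1)^{rM}N_V(\theta s),\label{upper}\\
N_V(s)&\le(2s+1)^{rM}N_W(\theta s).\label{lower}
\end{align}
These give $\ce(W)\le\theta\,\ce(V)$ and $\ce(V)\le\theta\,\ce(W)$, and the
theorem follows by letting $M\to\infty$.

Both proofs use Macaulay's standard monomials. Let $I$ be a homogeneous ideal
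in a positively graded polynomial ring with finite-dimensional homogeneous
components, and order monomials by weight and then lexicographically. A
monomial is \emph{standard} if it is not the leading monomial of an element of
$I$. Standard monomials form a basis of the quotient, and every divisor of a
standard monomial is standard.

\medskip
\emph{Proof of (\ref{upper}).} Let $E^p$ be Li's filtration, spanned by the
vectors
$$u^1_{(-1-n_1)}\cdots u^k_{(-1-n_k)}\vac,\qquad
u^i\in V,\quad n_i\ge0,\quad \sum_in_i\ge p .$$
By \cite{L2}, $\bigoplus_pE^p/E^{p+1}$ is a commutative associative algebra
under the $(-1)$--st product, its degree zero part is $R_V$, and it is
generated by the classes $y_{i,j}$ of $T^ja^i$. The variable $y_{i,j}$ has Li
degree $j$ and weight $\Delta_i+j$. This algebra has the same graded dimension
as $V$.

By (\ref{mult}) we have $E^p\subset F^p$. Moreover, $u_{(-1)}$ raises $F$ by
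$\half$ for $u\in\m$. Let $\m_x$ be the image of $\m$ in $R_V$. Then
$V/F^{s+1/2}$ has a filtration whose subquotients are quotients of
$$(E^p/E^{p+1})\big/\m_x^{2s+1}(E^p/E^{p+1}),\qquad 0\le p\le s .$$
The $R_V$--module $E^p/E^{p+1}$ is generated by the standard monomials of Li
degree $p$ in the variables with $j\ge1$, and
$\dim R_V/\m_x^{2s+1}\le(2s+1)^r$.

Write each such monomial, for $p\le s$, as a monomial in the variables with
$1\le j<M$ times a monomial in the variables with $j\ge M$. There are at most
$(s+1)^{r(M-1)}$ possibilities for the first factor. The second factor is
standard and has weight at most $\theta s$, so there are at most
$N_V(\theta s)$ possibilities for it. This proves (\ref{upper}).

\medskip
\emph{Proof of (\ref{lower}).} Let $A^p$ be the span of the functionals
$$\varepsilon\circ a^{i_1}_{(n_1)}\cdots a^{i_k}_{(n_k)},\qquad
\Delta_{i_1}+\dots+\Delta_{i_k}\le p ,$$
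in the graded dual $V'$. A vector $b\in V_h$ is a linear combination of normally
ordered products of derivatives of generators whose weights add up to at most
$h$. On a fixed weight space, a mode of such a product is a finite sum of words
in the modes of these generators. Hence $A^p\circ b_{(n)}\subset A^{p+h}$.
Since $V$ is simple, (\ref{nonvanishing}) now shows that $\bigcup_pA^p=V'$.

By the commutator formula, $[a^i_{(m)},a^j_{(n)}]$ maps $A^p$ into
$A^{p+\Delta_i+\Delta_j-1}$. So the symbols of the modes commute on $\gr_AV'$,
and this space is generated by $\varepsilon$. Call $n+1-\Delta_i$ the
\emph{depth} of $a^i_{(n)}$; it is the amount by which this mode lowers the
weight. Modes of depth at most zero annihilate $\varepsilon$. Therefore
$\gr_AV'$ is a quotient of the polynomial ring in the modes of positive depth.
Fix an order of the factors in each standard monomial $U$. Then the functionals
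$\varepsilon\circ U$ form a basis of $V'$.

Let $\mathcal B$ be the set of standard monomials of total depth at most $s$
all of whose factors have depth at least $M$. There are at most $rM$ modes of
positive depth less than $M$. Factoring standard monomials as before, we get
$$N_V(s)\le(2s+1)^{rM}\,|\mathcal B| .$$
If $U$ has total depth $m$, then $x\circ U$ vanishes on $V_t$ for $t<m$ and
agrees with $\varepsilon\circ U$ on $V_m$. Hence the functionals $x\circ U$,
$U\in\mathcal B$, are linearly independent.

For each factor $a^i_{(n)}$ of $U\in\mathcal B$, the number $n+1$ is at most
$\theta$ times the depth. By (\ref{mult}), $UF^t\subset\m$ for $t>\theta s$.
So all these functionals factor through a quotient of $V$ of dimension
$N_W(\theta s)$. Thus $|\mathcal B|\le N_W(\theta s)$, which proves
(\ref{lower}). \qed

\section{Consequences and examples}
\label{sect-appl}

\subsection{Reduction at a point}

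Let $M_\ell$ be the Weyl vertex algebra generated by a symplectic space of
dimension $2\ell$, placed in weight $\half$. We recall the decoupling of free
fields (cf. \cite{GS}, \cite{K}). Let $\cE$ be $M_\ell$, or its tensor product
with finitely many pairs of charged free fermions of weight $\half$. Every
graded $\cE$--module with weights bounded below is isomorphic to
$\cE\otimes\Omega$, where $\Omega$ is the joint kernel of the non-negative
modes of the generators.

\begin{corollary}\label{cor-red}
Let $R_V$ be finitely generated, and let $2\ell$ be the rank of its Poisson
bracket at $x\in X_V$. Then
$$S_x(V)\cong M_\ell\otimes S_x^\perp(V),$$
where $S_x^\perp(V)$ is simple, self-dual, of CFT type, and has no vectors of
weight $\half$. If $V$ is simple and of CFT type, then
$$\ce(V)=2\ell+\ce(S_x^\perp(V)).$$
\end{corollary}

\begin{proof}
The weight $\half$ space of $S_x(V)$ is $\m/D^2$. This is the quotient of $\m$
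by the radical of the form $x(a_{(0)}b)=\{a,b\}(x)$, so it generates $M_\ell$.
Let $S_x^\perp(V)$ be the commutant of $M_\ell$. Decoupling gives the
factorization, and a tensor factor of a simple vertex algebra is simple. The
commutant is stable under $L(1)$, since
$[L(1),u_{(n)}]=-(n+1)u_{(n+1)}$ for $u$ of weight $\half$.

We have $\log N_{M_\ell}(s)\sim\pi\sqrt{4\ell s/3}$ for $\ell>0$, and the
maximum of $\sqrt{c_1s_1}+\sqrt{c_2s_2}$ subject to $s_1+s_2=s$ is
$\sqrt{(c_1+c_2)s}$. So tensoring with $M_\ell$ raises $\ce$ by $2\ell$. A
vertex algebra of CFT type with $R_V$ finitely generated is finitely strongly
generated, and Theorem~\ref{thm-growth} applies.
\end{proof}

\subsection{Computing scaling limits}

\begin{proposition}\label{prop-dense}
Let $\phi:V\to E$ be a homomorphism of vertex algebras, let $y$ be a point of
$E$ with $\dim T_y^*<\infty$, and let $x=y\circ\phi$. If $T_x^*\to T_y^*$ is
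surjective, then $x$ is of finite type and $S_x(V)\cong S_y(E)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-P}, $\phi(V)+P^sE=E$ for all $s$. Hence $\phi(V)+F^sE=E$. So
$G^s=\phi^{-1}(F^sE)$ is a filtration at $x$ with $\gr_GV\cong S_y(E)$. Since
$G^d\subset D^d$, the point $x$ is of finite type. Now apply
Theorem~\ref{thm-main}(ii).
\end{proof}

In particular, the scaling limit at $x$ does not change when we pass to a
quotient on which $x$ is defined. As another example, the free field
realization of the universal Virasoro vertex algebra shows that its scaling
limit at every point other than the vertex is the rank one Heisenberg vertex
algebra.

\begin{remark}\label{rem-HV}
Let $V$ be the Heisenberg--Virasoro vertex algebra at level zero. It is freely
generated by a conformal vector $\omega$ and a field $J$ of weight one, with
$$[\omega_\lambda J]=(T+\lambda)J+\lambda^2\vac,\qquad [J_\lambda J]=0 .$$
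Give both generators filtration degree $\tfrac32$. By the PBW theorem, the
associated graded algebra is freely generated by two fields of weight
$\tfrac32$, with $[\omega_\lambda J]=\lambda^2\vac$ and
$[\omega_\lambda\omega]=[J_\lambda J]=0$. It is self-dual, so it is
$S_\varepsilon(V)$. It has no conformal vector, since its weight two space is
zero.

The filtration is separated and the ideals of $V$ are graded, so $V$ is simple
by Theorem~\ref{thm-main}(iii). But $(J,J)_1=0$. Thus nondegeneracy cannot be
replaced by simplicity in Theorem~\ref{thm-scale}.
\end{remark}

\subsection{Free field realizations}

When the limit has a conformal vector, it determines the completion
$\widehat V=\varprojlim V/F^s$. All products extend to $\widehat V$ by
continuity.

\begin{theorem}\label{thm-lin}
Let $x$ be of finite type. Suppose that $W=S_x(V)$ contains a vector
$\bar\omega\in W_2$ with $\bar\omega_{(0)}=T$ and $\bar\omega_{(1)}=L(0)$. Then
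there is an isomorphism $\widehat V\cong\prod_sW_s$ which preserves all
products. In particular, if $V$ is simple and $R_V$ is finitely generated, then
$V$ embeds in the completion of $M_\ell\otimes S_x^\perp(V)$.
\end{theorem}

\begin{proof}
Lift $\bar\omega$ to $\omega\in F^2$. Then $\delta=T-\omega_{(0)}$ is a
derivation which raises $F$ by $\tfrac32$. Suppose that it raises $F$ by some
$h\ge\tfrac32$. Let $\bar\delta$ be the induced derivation of $W$ of degree
$h$, and put $u=\bar\delta\bar\omega\in W_{h+2}$. Then
$$u_{(0)}=[\bar\delta,T]=0,\qquad u_{(1)}=[\bar\delta,L(0)]=-h\bar\delta .$$
Skew-symmetry gives $0=u_{(0)}\bar\omega\equiv(h+1)Tu$ modulo $T^2W$. By
Proposition~\ref{prop-dual}(i), $T$ is injective in positive weights. So $u=Tv$
with $v\in W_{h+1}$, and $\bar\delta=v_{(0)}/h$. After we add a lift of $v/h$
to $\omega$, the derivation $\delta$ raises $F$ by $h+\half$.

In the limit we obtain $\omega\in\widehat V$ with $\omega_{(0)}=T$. By the
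commutator formula, $H=\omega_{(1)}$ satisfies
$$H(a_{(n)}b)=(Ha)_{(n)}b+a_{(n)}Hb-(n+1)a_{(n)}b .$$
It preserves $F$ and acts on $W_s$ by the scalar $s$. Hence $\widehat V$ is the
product of the eigenspaces of $H$, and the eigenspace with eigenvalue $s$ maps
isomorphically onto $W_s$. The displayed identity shows that this
identification preserves all products.
\end{proof}

\section{Scaling limits of $V^k(\g)$ at nilpotent points}
\label{sect-affine}

In this section we compare Corollary~\ref{cor-red} with Drinfeld--Sokolov
reduction. Let $\g$ be a simple Lie algebra, let $k\ne-h^\vee$, and let
$V=V^k(\g)$ be the universal affine vertex algebra. Fix an
$\mathfrak{sl}_2$--triple $(e,h,f)$, and grade $\g=\bigoplus_j\g_j$ by
$\operatorname{ad}h/2$. Let $\{u_\alpha\}$ be a homogeneous basis of
$\n=\g_{>0}$. We take the point $x=-(f|\cdot)$ of $X_V=\g^*$.

We recall the construction from \cite{KRW} and \cite{KW}. Let $\mathcal F$ be
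the free field algebra generated by odd pairs $\varphi_\alpha,\varphi^\alpha$
and by even fields $\Phi_\alpha$ ($u_\alpha\in\g_{1/2}$), with
$[{\Phi_\alpha}_\lambda\Phi_\beta]=(f|[u_\alpha,u_\beta])$. Put $\Phi_\alpha=0$
for the other $\alpha$. The complex $C=V\otimes\mathcal F$ is graded by ghost
number, and its differential is $d_{(0)}$, where
$$d=\sum_\alpha\hat u_\alpha\varphi^\alpha
+(\text{a term cubic in }\varphi_\alpha,\varphi^\alpha),\qquad
\hat u_\alpha=u_\alpha+(f|u_\alpha)\vac+\Phi_\alpha .$$
Then $\cW^k(\g,f)=H^0(C)$.

For $a\in\g$ one has a current $J^{(a)}$, equal to $a$ plus a term bilinear in
the odd fields. By \cite[Theorem 4.1]{KW}, $\cW^k(\g,f)$ is strongly generated
by cocycles $J^{\{a\}}$ of weight $1+j$, for $a\in\g^f\cap\g_{-j}$. The
difference $J^{\{a\}}-J^{(a)}$ is a linear combination of normally ordered
products of the fields $J^{(b)}$ with $b\in\g_{-i}$, $0\le i<j$, the fields
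$\Phi_\alpha$, and their derivatives. For this grading the simple quotient
$\cW_k(\g,f)$ is self-dual (cf. \cite{AvE}).

\begin{theorem}\label{thm-DS}
We have $S_x^\perp(V^k(\g))\cong\cW_k(\g,f)$. The same holds for every quotient
of $V^k(\g)$ whose associated variety contains $x$.
\end{theorem}

\begin{proof}
Grade $\mathcal F$ so that all generators have weight $\half$. The filtrations
$P$ and $F$ of $V$ then give tensor product filtrations of $C$, which satisfy
(\ref{mult}). We denote them by the same letters. We have
$d\in P^1C\subset F^1C$, and in both cases its symbol is
$\bar d=\sum_\alpha\hat u_\alpha\varphi^\alpha$.

The radical of the form $x([a,b])$ on $\g$ is $\g^f$. Choose a complement of
$\g^f$ which contains $\n$. Together with $\mathcal F$, it generates a free
field algebra $\cE$ in $\gr_PC$ and in $\gr_FC$, and $\bar d\in\cE$. The even
generators of $\cE$ span a symplectic space of dimension
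$$\dim\g-\dim\g^f+\dim\g_{1/2}=2\dim\n ,$$
in which the $\hat u_\alpha$ span a Lagrangian subspace. Up to signs,
$\bar d_{(0)}$ sends $\varphi_\alpha$ to $\hat u_\alpha$, and sends the even
generator dual to $\hat u_\alpha$ to $\varphi^\alpha$. So the space of
generators is acyclic. As a complex, $\cE$ is the supersymmetric algebra on
these generators and their derivatives. Therefore $H(\cE)=\C$.

By decoupling, the cohomology of any graded $\cE$--submodule of $\gr_PC$ or of
$\gr_FC$ is its space $\Omega$, which lies in ghost number zero. In particular,
\begin{equation}\label{HF}
H(\gr_FC)=H^0(\gr_FC)=S_x^\perp(V).
\end{equation}
By Lemma~\ref{lem-P}, $H(\gr_PC)$ is generated by the central fields
$a\in\g^f$. Each product in $J^{\{a\}}-J^{(a)}$ has at least two factors or
contains a derivative, for reasons of weight. Since $x$ vanishes on
$\g_{\le0}$, we get $J^{\{a\}}\equiv a$ modulo $P^1C$. Hence every class in
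$H(\gr_PC)$ is represented by the symbol of a cocycle in $C$.

We now show the same for $F$. Let $\widehat C$ and $\widehat C'$ be the
completions of $C$ for $P$ and for $F$, taken in each ghost number. The spaces
$C/P^sC$ are finite-dimensional, so $\widehat C\to\widehat C'$ is surjective.
Its kernel $K$ is closed, and $\gr_PK$ is an $\cE$--submodule of $\gr_PC$. Thus
$H^1(\gr_PK)=0$, and $H^1(K)=0$ by completeness.

Let $w\in S_x^\perp(V)$ have weight $s$. By (\ref{HF}), it lifts to a cocycle
in $F^s\widehat C'$. Since $H^1(K)=0$, this cocycle lifts to a cocycle
$\hat z\in\widehat C$. By the statement about $P$, we can subtract finitely
many cocycles and coboundaries of $C$ from $\hat z$ so that the result lies in
$P^{s+1/2}\widehat C$. The sum of the subtracted terms is a cocycle in $F^sC$
with symbol $w$.

Let $G^s$ be the image of $H^0(F^sC)$ in $\cW^k(\g,f)$. These spaces satisfy
(\ref{mult}). Since $H^{-1}(\gr_FC)=0$, a coboundary of ghost number zero which
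lies in $F^sC$ is the differential of an element of $F^sC$. So taking symbols
defines a homomorphism
$$\gr_G\cW^k(\g,f)\longrightarrow S_x^\perp(V).$$
It is injective, because a cocycle with exact symbol is cohomologous to a
cocycle of higher filtration degree. We have just shown that it is surjective.

The generators $J^{\{a\}}$ lie in $G^{1/2}$, so $G$ is a filtration at the
vertex. Theorem~\ref{thm-main}(ii), Proposition~\ref{prop-dense} and
Theorem~\ref{thm-scale} give
$$S_x^\perp(V)\cong S_\varepsilon(\cW^k(\g,f))\cong
S_\varepsilon(\cW_k(\g,f))\cong\cW_k(\g,f).$$
The assertion about quotients follows from Proposition~\ref{prop-dense}.
\end{proof}

Let $L_k(\g)$ be the simple affine vertex algebra and let $\mathcal O_f$ be the
orbit of $f$. In this case Corollary~\ref{cor-red} takes the following form,
which at admissible levels is known from character formulas (cf. \cite{AvEM}).

\begin{corollary}
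Let $k\ne-h^\vee$ and $\mathcal O_f\subset X_{L_k(\g)}$. Then
$$\ce(\cW_k(\g,f))=\ce(L_k(\g))-\dim\mathcal O_f .$$
\end{corollary}

\end{document}
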